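\documentclass[12pt]{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\setlist[enumerate]{label=\textup{(\arabic*)}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\AGL}{\operatorname{AGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Trans}}
\newcommand{\inv}{^{-1}}

\title[Intersections and normalizers in black-box groups]{Intersections and normalizers in solvable black-box groups in quantum polynomial time}
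\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give polynomial-time quantum algorithms for Group Intersection and Coset Intersection in solvable black-box groups, answering a question of Watrous from 2001. We also compute centralizers and normalizers, and decide conjugacy of elements and of subgroups. No bound is imposed on the derived length or on the primes dividing the group order. The algorithms extend to subgroups with bounded non-abelian composition factors inside any black-box group whose non-abelian composition factors have polynomial permutation degree. The main step is a quantum algorithm for transporting vectors and subspaces under linear actions over an arbitrary finite field. It also computes the intersection of two solvable matrix groups, whatever group they generate together.
\end{abstract}

\maketitle

\section{Introduction}

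Black-box groups were introduced by Babai and Szemer\'edi \cite{BS84} as a common model for computing in permutation groups, matrix groups and other finite groups. Elements are encoded by binary strings, an oracle multiplies them, and subgroups are specified by generators. Classically, even the order of an abelian black-box group cannot be found in polynomial time. Watrous \cite{Wat01} showed that a quantum computer can find the order of any \emph{solvable} black-box group, and test membership in it, in polynomial time. Ivanyos, Magniez and Santha \cite{IMS03} added constructive membership, presentations and composition series by implementing the algorithms of Beals and Babai \cite{BB93}.

In the concluding section of \cite{Wat01}, Watrous singled out two problems that his method left open: \emph{Group Intersection} and \emph{Coset Intersection} for two subgroups of a solvable black-box group. They belong to a list of problems on solvable groups studied by Arvind and Vinodchandran \cite{AV97}.

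Fenner and Zhang \cite{FZ04} reduced these problems to the stabilizer and orbit coset problems of Friedl, Ivanyos, Magniez, Santha and Sen \cite{FIMSS14}. This solves Coset Intersection if one of the two solvable subgroups is \emph{smoothly solvable}, and Group Intersection if one of them has a smoothly solvable commutator subgroup. Smooth solvability requires bounded derived length, and derived factors of bounded exponent up to direct factors of polylogarithmic order. The restriction is hard to remove along that route, since the general stabilizer problem contains the dihedral hidden subgroup problem. More recently, polynomial-time quantum algorithms were found for the semidirect discrete logarithm problem in solvable groups \cite{II24}, for conjugacy in metabelian groups \cite{MU26}, and for chief series and minimum generating sets \cite{DKST26}.

Our first result answers Watrous's question.

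\begin{mainthm}[Theorem~\ref{thm:bb}, solvable case]\label{main:solvable}
Let $G$ be a solvable black-box group. Given subgroups $H,K,K'\le G$ and elements $x,a,b\in G$, the following sets can be computed in quantum polynomial time:
\begin{enumerate}[label=\textup{(\ref{main:solvable}.\arabic*)}]
\item\label{it:int} $H\cap xK$;
\item\label{it:conj} $\{h\in H: hah\inv=b\}$;
\item\label{it:norm} $\{h\in H: hKh\inv=K'\}$.
\end{enumerate}
\end{mainthm}

Each of these sets is empty or a coset, and the algorithm returns a representative and generators of the corresponding subgroup. In particular it finds $H\cap K$, $C_H(a)$ and $N_H(K)$. It also decides double coset membership, because $y\in HxK$ if and only if $H$ meets $yx\inv(xKx\inv)$.

We do not solve any new case of the hidden subgroup problem. Along a normal series of $G$, the relevant actions of $H$ break into affine actions on vector spaces, and a quantum computer can write down their matrices. The orbits may be exponentially long, but explicit matrices allow us to decompose the space. This leads to our second result. As usual, $\Gamma_d$ denotes the class of finite groups whose non-abelian composition factors embed in $\Sym(d)$. It contains every solvable group.

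\begin{mainthm}[Theorem~\ref{thm:linear}, Corollary~\ref{cor:matrix}]\label{main:linear}
Fix $d$, and let $H\le\GL_n(\F_q)$ belong to $\Gamma_d$. The set of elements of $H$ carrying one given vector to another, or one given subspace to another, can be computed in quantum time polynomial in $n$, $\log q$ and the number of generators. The same holds for $H\cap xK$, where $x\in\GL_n(\F_q)$ and $K\le \GL_n(\F_q)$ belongs to $\Gamma_d$.
\end{mainthm}

The closest earlier result is classical. Luks \cite{Luks92} solved these problems for solvable matrix groups under the assumption that the primes dividing the group order, other than the characteristic, are polynomially bounded. Luks and Miyazaki \cite{LM11} developed the method for linear representations of permutation groups in $\Gamma_d$. Our recursion follows their divide-and-conquer scheme. The point to be established is that the size of the primes can be removed from its cost. We arrange that only transversals of size polynomial in the \emph{dimension} are listed, and that every terminal case reduces to linear algebra and to fibres of explicit homomorphisms.

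Theorem~\ref{main:linear} also allows non-solvable ambient groups. Following \cite{BB93}, let $\nu(G)$ be the least positive integer $\nu$ with $G\in\Gamma_\nu$.

\begin{mainthm}[Theorem~\ref{thm:bb}]\label{main:general}
Fix $d$. Let $G$ be any black-box group, let $H\le G$ belong to $\Gamma_d$, and let $K,K'\le G$ be arbitrary. The sets \ref{it:int}--\ref{it:norm} can be computed in quantum time polynomial in the input size and $\nu(G)$.
\end{mainthm}

The descent along a normal series used here is a standard technique for polycyclic presentations; see Glasby and Slattery \cite{GS90}, and also \cite{Luks92,LM11}. We include full proofs of both the descent and the recursion, since their running times in the black-box model are what is at issue. The limits of the results are discussed in Remark~\ref{rem:limits}.

\subsection*{Structure of the paper}
Section~\ref{sec:pre} states the results that we quote and derives some basic subroutines. In Section~\ref{sec:irr} we find, for an irreducible linear group in $\Gamma_d$, either a system of imprimitivity or a cyclic normal subgroup of small index. Section~\ref{sec:lin} uses this alternative to prove Theorem~\ref{main:linear}. Theorems~\ref{main:solvable} and~\ref{main:general} are proved in Section~\ref{sec:bb}.

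\subsection*{Notation and standing assumptions}
All groups are finite. As in \cite{Wat01}, elements of a black-box group $G$ have unique encodings of a common length $\ell$, so that $|G|\le 2^\ell$. Algorithms may use the gate $|g,h\rangle\mapsto|g,gh\rangle$ and its inverse. Subgroups are given by generators, and homomorphisms by the images of generators. Finite fields are given explicitly, with their characteristic in binary.

The integer $d$ is fixed, and the degrees of our polynomial bounds may depend on it. A task in $G$ can be done \emph{efficiently} if a quantum algorithm performs it, with error probability at most $\varepsilon$, in time polynomial in the input size, $\nu(G)$ and $\log(1/\varepsilon)$. For $G\in\Gamma_d$ this means quantum polynomial time. Our subroutines have classical inputs and outputs and are called polynomially often. Their errors are therefore controlled by a union bound, and we do not track them.

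If $H$ acts on a set containing $u$ and $v$, we write $H_u$ for the stabilizer of $u$ and
\[
\Tr_H(u,v)=\{h\in H:h\cdot u=v\}
\]
for the \emph{transporter}. It is empty or a left coset of $H_u$. To compute it means to report that it is empty, or to give one of its elements and generators of $H_u$.

\section{Preliminaries}\label{sec:pre}

\subsection{The classes \texorpdfstring{$\Gamma_d$}{Gamma d}}
Each class $\Gamma_d$ is closed under subgroups, quotients and extensions (see \cite{Luks82,LM11}). In particular, $\nu(L)\le\nu(G)$ for every section $L$ of $G$. We quote two results on permutation groups in $\Gamma_d$.

\begin{thm}[Babai--Cameron--P\'alfy \cite{BCP82}]\label{thm:BCP}
There is an integer $c=c(d)\ge1$ such that every primitive permutation group of degree $m$ in $\Gamma_d$ has order at most $m^c$.
\end{thm}

\begin{thm}[Luks \cite{Luks82}, Luks--Miyazaki \cite{LM11}]\label{thm:LM}
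Given $P,Q\le\Sym(\Omega)$ with $P\in\Gamma_d$, one can compute $P\cap Q$ and $N_P(Q)$ in deterministic polynomial time.
\end{thm}

The letter $c$ always denotes the constant of Theorem~\ref{thm:BCP}.

\begin{lem}\label{lem:chiefbound}
If $X$ is a chief factor of $G\in\Gamma_d$, then $|G:C_G(X)|\le|X|^c$.
\end{lem}

\begin{proof}
The group $X\rtimes G\in\Gamma_d$ acts transitively on $X$, with $X$ acting by left translation and $G$ by conjugation. A block containing $1$ is a $G$-invariant subgroup of $X$, so the action is primitive. The induced permutation group contains a copy of $G/C_G(X)$, and Theorem~\ref{thm:BCP} applies.
\end{proof}

We use two standard facts about a simple subnormal subgroup $S$ of a group (see \cite[Chapters 2 and 9]{Isaacs}). If $S$ has prime order $r$, its normal closure is an $r$-group. If $S$ is non-abelian, its normal closure is a minimal normal subgroup and is the direct product of the conjugates of $S$. We also use the bound
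\begin{equation}\label{eq:out}
|\Out(T)|=O(\log|T|)
\end{equation}
for non-abelian simple groups $T$. It follows from the classification and the orders tabulated in \cite{Atlas}. Neither \eqref{eq:out} nor Theorem~\ref{thm:LM} is needed for Theorems~\ref{main:solvable} and~\ref{main:linear}.

\subsection{Quantum subroutines}
Quantum computation enters only through integer factoring \cite{Shor97} and the following theorem.

\begin{thm}[{\cite[Theorems 6 and 10]{IMS03}}]\label{thm:IMS}
Let $L$ be a black-box group and $N$ a given solvable normal subgroup, possibly trivial. One can efficiently
\begin{enumerate}
\item express a given element of $L/N$ by a straight-line program in the given generators;
\item compute the order and a presentation of $L/N$;
\item compute a composition series of $L/N$, together with a faithful permutation representation of each non-abelian factor, of degree polynomial in the input size and $\nu(L)$.
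\end{enumerate}
\end{thm}

These are Las Vegas algorithms relative to abelian subproblems, such as order finding. The error in those subproblems can be reduced by repetition, which gives the dependence on $\varepsilon$ required by our convention.

\begin{lem}\label{lem:tools}
Let $G$ be a black-box group and $L\le G$. The following can be done efficiently.
\begin{enumerate}
\item\label{t:basic} Test membership in $L$, reduce its generating set to at most $\log_2|L|$ elements, and compute its normal closure in $G$ and its commutator subgroup.
\item\label{t:trans} List a left transversal of a given subgroup of $L$ of polynomially bounded index.
\item\label{t:hom} Compute $\ker\varphi$, and preimages of given elements and subgroups of $\varphi(L)$. Here $\varphi$ is either a given homomorphism from $L$ to a black-box group, or the natural map $L\to LN/N$ for a given solvable normal subgroup $N$ of $G$.
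\item\label{t:series} Refine a pair $N'\le N$ of solvable normal subgroups of $G$ to a series of normal subgroups of $G$ with elementary abelian factors. In each factor, compute a basis, the coordinates of a given element, and the matrix of conjugation by a given element of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{t:basic} We have $g\in L$ if and only if $|\langle L,g\rangle|=|L|$. Discard each generator that lies in the subgroup generated by its predecessors. For the normal closure, adjoin conjugates of generators by generators of $G$ for as long as this enlarges the subgroup. There are at most $\ell$ enlargements. The commutator subgroup is the normal closure in $L$ of the commutators of the generators.

\ref{t:trans} Enumerate the orbit of the trivial coset, comparing cosets by membership tests.

\ref{t:hom} To lift an element of $\varphi(L)$, express it in the images of the generators of $L$ and evaluate the same program in $L$. For the kernel we argue as in \cite[Theorem 8]{IMS03}. Compute a presentation of $\varphi(L)$ on generators $q_1,\dots,q_r$, with lifts $k_1,\dots,k_r\in L$. For each generator $s$ of $L$, find a program $w_s$ with $\varphi(s)=w_s(q_1,\dots,q_r)$. Let $L_0$ be the normal closure in $L$ of the elements $s\inv w_s(k_1,\dots,k_r)$ and of the relators evaluated at the $k_j$. Then $L_0\le\ker\varphi$, and $L/L_0$ is a quotient of $\varphi(L)$. Hence $L_0=\ker\varphi$. The preimage of a subgroup is generated by the kernel and by lifts of its generators.

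\ref{t:series} If $N\ne N'$, find a prime $p$ dividing $|N:[N,N]N'|$. The subgroup generated by $[N,N]N'$ and the $p$-th powers of the generators of $N$ is normal in $G$. The quotient of $N$ by it is a non-trivial elementary abelian $p$-group. Continue with this subgroup in place of $N$. A basis of a factor is obtained by discarding redundant generators. To find the coordinates of an element, express it by a straight-line program in the basis and evaluate that program on the standard basis vectors. Applying this to conjugates of the basis elements gives the matrices.
\end{proof}

We reduce generating sets after every step, so that they never have more than $\ell$ elements.

\subsection{Modules and minimal normal subgroups}
For $B\le\GL(V)$, with $V$ a vector space over $\F_p$, we write $\F_p[B]$ for the linear span of $B$ in $\End(V)$. A basis of this algebra can be found by linear algebra.

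\begin{thm}[R\'onyai \cite{Ron90}]\label{thm:Ronyai}
There are Las Vegas algorithms, polynomial in $n$, $\log p$ and the number of input matrices, for the following tasks:
\begin{enumerate}
\item find a proper non-zero subspace of $\F_p^n$ invariant under given matrices, or decide that none exists;
\item decompose a semisimple algebra of $n\times n$ matrices over $\F_p$ into simple ideals.
\end{enumerate}
\end{thm}

The next lemma is the step needed to build a chief series; compare \cite{DKST26}.

\begin{lem}\label{lem:minnormal}
Let $A<D$ be normal subgroups of a black-box group $G$, with $A$ solvable. One can efficiently find $M\le D$ such that $M/A$ is a minimal normal subgroup of $G/A$.
\end{lem}

\begin{proof}
Let $S/A$ be the last non-trivial term of a composition series of $D/A$, and let $M_0\le D$ be the normal closure of $S$ in $G$. If $S/A$ is non-abelian, take $M=M_0$. Otherwise $M_0$ is solvable. Refine $A<M_0$ by Lemma~\ref{lem:tools}\ref{t:series}. Use Theorem~\ref{thm:Ronyai} repeatedly to find an irreducible $G$-submodule of the lowest factor, and let $M$ be its preimage.
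\end{proof}

\section{Irreducible linear groups}\label{sec:irr}

The goal of this section is the following alternative, a version of the reduction used in \cite{Luks92,LM11}. The index bound in it does not involve $p$.

\begin{prop}\label{prop:irr}
There is a constant $c'=c'(d)$ with the following property. Let $V=\F_p^n$, and let $G\le\GL(V)$ be an irreducible group in $\Gamma_d$. One can efficiently find one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{alt:imp} a decomposition $V=V_1\oplus\dots\oplus V_m$, with $m\ge2$, whose summands are permuted primitively by $G$;
\item\label{alt:field} a normal subgroup $A$ of $G$ such that $\F_p[A]$ is a field and $|G:A|\le n^{c'}$.
\end{enumerate}
\end{prop}

We first describe when each outcome occurs. In the next two lemmas, $G$ and $V$ are as in the proposition.

\begin{lem}\label{lem:clifford}
Given a normal subgroup $B$ of $G$, one can efficiently either verify that $\F_p[B]$ is simple or find a decomposition as in~\ref{alt:imp}.
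\end{lem}

\begin{proof}
By Clifford's theorem, $V$ is a semisimple $B$-module, so $\F_p[B]$ is a semisimple algebra. Compute its simple ideals $I_1,\dots,I_k$, and suppose that $k\ge2$. The group $G$ permutes the summands of $V=\bigoplus_j I_jV$, and it does so transitively because it is irreducible. Find a block system for this action, with at least two blocks, on which $G$ is primitive. This takes polynomial time \cite{Seress}. Adding the summands within each block gives~\ref{alt:imp}.
\end{proof}

\begin{lem}\label{lem:index}
Let $A$ be a normal subgroup of $G$ such that $\F_p[A]$ is a field. Let $M_1,\dots,M_k$, with $k\ge0$, be pairwise commuting normal subgroups of $G$ such that $Z(M_i)=A$ and $M_i/A$ is a chief factor of $G$. Put $B=AM_1\cdots M_k$. If $\F_p[B]$ is simple and $C_G(B)=A$, then
\[
|G:A|\le n^{1+e(c+1)},\qquad\text{where } e=\max\{2,\log_2 d!\}.
\]
\end{lem}

\begin{proof}
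We first show that
\begin{equation}\label{eq:P}
P:=\prod_{i=1}^k|M_i:A|\le n^e .
\end{equation}
We may assume $k\ge1$. Form a list $S_1,\dots,S_r$ consisting of those $M_i$ for which $M_i/A$ is abelian, and of the preimages of the simple direct factors of the remaining $M_i/A$. Then $B=S_1\cdots S_r$ and $P=\prod_j|S_j:A|$.

The groups $S_j$ commute pairwise. This needs checking only for distinct $S_j,S_{j'}$ in the same $M_i$. For $s\in S_j$, the map $t\mapsto[s,t]$ is then a homomorphism from $S_{j'}/A$ to the central subgroup $A$. It is trivial because $S_{j'}/A$ is perfect.

Let $W$ be an irreducible $B$-submodule of $V\otimes\overline{\F}_p$. Since $\F_p[B]$ is simple, it acts faithfully on $W$, and hence so does $B$. As an irreducible module for $S_1\times\dots\times S_r$, the space $W$ is a tensor product $W_1\otimes\dots\otimes W_r$ of irreducible $S_j$-modules. Each $W_j$ is faithful, because the restriction of $W$ to $S_j$ is a multiple of it.

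If $S_j/A$ is non-abelian simple, then $\dim W_j\ge2$, so
\[
|S_j:A|\le d!\le(\dim W_j)^e .
\]
If $S_j/A$ is abelian, then $A=Z(S_j)$ acts on $W_j$ by scalars. Each $s\in S_j$ gives a common eigenvector for the conjugation action of $S_j$ on $\End(W_j)$, with character $t\mapsto tst\inv s\inv$. Distinct cosets of $Z(S_j)$ give distinct characters. Hence $|S_j:A|\le(\dim W_j)^2$. Multiplying over $j$ and using $\dim W\le n$ proves \eqref{eq:P}.

Now let $C$ consist of the elements of $G$ that centralize $A$ and every $M_i/A$. The group $G/C_G(A)$ embeds in the automorphism group of the field $\F_p[A]$, whose degree is at most $n$. Together with Lemma~\ref{lem:chiefbound}, this gives $|G:C|\le nP^c$. Sending $g\in C$ to the maps $yA\mapsto gyg\inv y\inv$ defines a homomorphism
\[
C\longrightarrow\prod_{i=1}^k\Hom(M_i/A,A)
\]
with kernel $C_G(B)=A$. The group $A$ is cyclic, since it lies in a finite field. Therefore $|\Hom(M_i/A,A)|\le|M_i:A|$, and $|C:A|\le P$. We conclude that $|G:A|\le nP^{c+1}$.
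\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irr}]
We maintain an abelian normal subgroup $A$ and a list of pairwise commuting normal subgroups $M_1,\dots,M_k$ such that $Z(M_i)=A$ and $M_i/A$ is a chief factor. Write $B=AM_1\cdots M_k$. Start with $A=1$ and the empty list, and repeat the following steps.
\begin{enumerate}
\item Apply Lemma~\ref{lem:clifford} to $A$ and to $B$. If it produces a decomposition, return it. Otherwise $\F_p[A]$ is a field and $\F_p[B]$ is simple.
\item Compute $D=C_G(B)$ as the kernel of the conjugation representation of $G$ on $\F_p[B]$. It is normal in $G$ and contains $A$. If $D=A$, return $A$.
\item By Lemma~\ref{lem:minnormal}, find a chief factor $M/A$ with $M\le D$. If $M$ is abelian, replace $A$ by $M$ and empty the list. Otherwise append $M$ to the list.
\end{enumerate}
If $M$ is non-abelian, then $Z(M)$ is normal in $G$ and $A\le Z(M)<M$, so $Z(M)=A$. Moreover $M$ centralizes $B$, so it commutes with the $M_i$ and is not contained in $B$. Thus the conditions on the list are preserved. Each round either enlarges $A$, or keeps $A$ and enlarges $B$. There are consequently at most $(1+\log_2|G|)^2$ rounds. A subgroup returned in the second step satisfies~\ref{alt:field} by Lemma~\ref{lem:index}.
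\end{proof}

\section{Transporters for linear actions}\label{sec:lin}

In this section we prove the following theorem and deduce Theorem~\ref{main:linear}.

\begin{thm}\label{thm:linear}
Let $H\in\Gamma_d$ be a black-box group, and let $V=\F_p^n$.
\begin{enumerate}
\item\label{lin:vec} Given an affine action $\alpha\colon H\to\AGL(V)$ and $u,v\in V$, one can efficiently compute $\Tr_H(u,v)$.
\item\label{lin:sub} Given a linear action $\lambda\colon H\to\GL(V)$ and subspaces $U,U'\le V$, one can efficiently compute $\Tr_H(U,U')$.
\end{enumerate}
\end{thm}

At the outset we replace $H$ by the graph of its action, so that the encoding of an element includes its matrix. Each recursive call concerns a subgroup of $H$ acting on an explicit linear or affine subquotient of $V$. Its matrices are obtained from the stored ones by linear algebra. Thus the inputs of all recursive calls obey one polynomial size bound.

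We will pass to subgroups of small index in the following way, which is valid for any action. If $t_1,\dots,t_k$ is a left transversal of $H_0\le H$, then
\begin{equation}\label{eq:union}
\Tr_H(u,v)=\bigcup_{j=1}^k t_j\Tr_{H_0}(u,t_j\inv\cdot v).
\end{equation}
Suppose that the non-empty sets on the right are $g_1(H_0)_u,\dots,g_s(H_0)_u$, with $s\ge1$. Then the transporter is $g_1H_u$, and $H_u$ is generated by $(H_0)_u$ and the elements $g_1\inv g_j$.

\subsection{Vectors}
Write $\lambda\colon H\to\GL(V)$ for the linear part of $\alpha$. The recursion has two terminal cases. The first uses the familiar linearization of commutative orbit problems; compare \cite{KL86,BBCIL96}.

\begin{lem}\label{lem:abelian}
If $\alpha(H)$ is abelian, then $\Tr_H(u,v)$ can be computed efficiently.
\end{lem}

\begin{proof}
Regard $\AGL(V)$ as a subgroup of $\GL(V\oplus\F_p)$, and put $\hat u=(u,1)$ and $\hat v=(v,1)$. Let $\mathcal A=\F_p[\alpha(H)]$ and $Y=\mathcal A\hat u$. If $\hat v\notin Y$, the transporter is empty. Otherwise solve a linear system to find $r\in\mathcal A$ with $r\hat u=\hat v$. Since $\mathcal A$ is commutative,
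\[
h\cdot u=v\iff(\alpha(h)-r)\hat u=0\iff\alpha(h)|_Y=r|_Y .
\]
If $r|_Y$ is singular, there is no such $h$. Otherwise $r|_Y$ and $\alpha(H)|_Y$ generate an abelian matrix group, in which we test whether $r|_Y\in\alpha(H)|_Y$. If so, Lemma~\ref{lem:tools}\ref{t:hom} computes its fibre under $h\mapsto\alpha(h)|_Y$.
\end{proof}

\begin{lem}\label{lem:translations}
If $\alpha(H)$ contains all translations of $V$, then $\Tr_H(u,v)$ can be computed efficiently.
\end{lem}

\begin{proof}
For a given $w\in V$, we can find $k(w)\in H$ acting as translation by $w$. Then $k(v-u)$ lies in the transporter. Let $L$ be generated by $\ker\alpha$ and the elements $k(u-s\cdot u)s$, where $s$ runs over the generators of $H$. We have $L\le H_u$ and $\lambda(L)=\lambda(H)$. Also $L$ contains $H_u\cap\ker\lambda=\ker\alpha$. Hence $L=H_u$.
\end{proof}

An invariant flag splits the problem into smaller ones, which are solved in succession.

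\begin{lem}\label{lem:vecflag}
Let $0=W_0<\dots<W_m=V$ be a given $\lambda(H)$-invariant flag. Computing $\Tr_H(u,v)$ reduces efficiently to at most one affine transporter problem of dimension $\dim W_i/W_{i-1}$ for each $i$, each for a subgroup of $H$.
\end{lem}

\begin{proof}
Put
\[
T_i=\{h\in H:h\cdot u\in v+W_i\},\qquad H_i=\{h\in H:h\cdot u\in u+W_i\}.
\]
Then $T_m=H$, and $T_0$ is the required set. If some $T_i$ is empty, we stop. Suppose that $T_i=h_iH_i$ is known. The group $H_i$ acts on the affine space $(u+W_i)/W_{i-1}$, which contains the images of $u$ and $h_i\inv\cdot v$. The set $T_{i-1}$ is $h_i$ times the transporter in $H_i$ between these images.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}\ref{lin:vec}]
We may assume $n\ge1$. Test $\lambda(H)$ for irreducibility by Theorem~\ref{thm:Ronyai}. If a proper non-zero invariant subspace $W$ is found, apply Lemma~\ref{lem:vecflag} to $0<W<V$ and recurse.

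Suppose that $\lambda(H)$ is irreducible. Compute $\ker\lambda$. It acts by translations, and the translation vectors form a $\lambda(H)$-invariant subspace. If this subspace is $V$, use Lemma~\ref{lem:translations}. Otherwise it is zero, and $\ker\lambda=\ker\alpha$. We then apply Proposition~\ref{prop:irr} to $\lambda(H)$.

In case~\ref{alt:field}, put $H_0=\lambda\inv(A)$. Its index is at most $n^{c'}$, and $\alpha(H_0)\cong A$ is abelian. Equation~\eqref{eq:union} and Lemma~\ref{lem:abelian} finish the computation without recursion.

In case~\ref{alt:imp}, let $H_0$ be the kernel of the action on $\{V_1,\dots,V_m\}$. Its index is at most $m^c$ by Theorem~\ref{thm:BCP}. Its linear part preserves the flag $W_i=V_1\oplus\dots\oplus V_i$, whose factors have dimension $n/m$. By \eqref{eq:union} and Lemma~\ref{lem:vecflag}, at most $m^{c+1}$ recursive calls in dimension $n/m$ suffice.

Apart from its recursive calls, each call takes polynomial time. Let $t(n)$ be the largest total number of calls arising from a problem of dimension $n$. We claim that $t(n)\le n^{c+2}$. Indeed $t(1)=1$, and by induction the two recursive cases contribute at most
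\begin{equation}\label{eq:rec}
1+n_1^{c+2}+n_2^{c+2}
\qquad\text{and}\qquad
1+m^{c+1}(n/m)^{c+2}
\end{equation}
calls, where $n_1,n_2\ge1$, $n_1+n_2=n$ and $2\le m\le n$. Both quantities are at most $n^{c+2}$.
\end{proof}

\subsection{Subspaces}
A subspace is not determined by the subspaces that it induces in the factors of a flag. The missing information is affine, so the previous subsection applies to it.

\begin{lem}\label{lem:subflag}
Let $0=W_0<\dots<W_m=V$ be a given $\lambda(H)$-invariant flag. Computing $\Tr_H(U,U')$ reduces efficiently to at most one subspace transporter problem in each $W_i/W_{i-1}$, each for a subgroup of $H$.
\end{lem}

\begin{proof}
Whenever we have found a coset $hH^*$ containing the transporter, we record $h$ and replace $(H,U')$ by $(H^*,h\inv U')$. If a necessary condition has no solution, we stop. In this way we arrange, by induction on $i$, that $U\cap W_i=U'\cap W_i$ and that this subspace is $H$-invariant. At $i=m$ the problem is solved.

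Suppose that $X=U\cap W_{i-1}=U'\cap W_{i-1}$ is invariant. Solve the transporter problem for the images of $U\cap W_i$ and $U'\cap W_i$ in $W_i/W_{i-1}$. After the resulting replacement,
\[
Y=(U\cap W_i)+W_{i-1}=(U'\cap W_i)+W_{i-1}
\]
is invariant as well. Now $(U\cap W_i)/X$ and $(U'\cap W_i)/X$ are the images of unique linear sections $s,s'$ of the projection $Y/X\to Y/W_{i-1}$. The linear sections form an explicit affine space of dimension at most $n^2$. The group $H$ acts affinely on it by conjugation. An element carries $U\cap W_i$ to $U'\cap W_i$ exactly when it carries $s$ to $s'$. Theorem~\ref{thm:linear}\ref{lin:vec} computes this transporter and completes the step.
\end{proof}

\begin{lem}\label{lem:field}
If $\lambda(H)$ lies in a given subfield $F$ of $\End(V)$ containing the identity, then $\Tr_H(U,U')$ can be computed efficiently.
\end{lem}

\begin{proof}
We may assume $\dim U=\dim U'$. By linear algebra, compute
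\[
E=\{f\in F:fU\subseteq U\}\quad\text{and}\quad\{f\in F:fU\subseteq U'\}.
\]
The first set is a subfield of $F$. If the second is zero, the transporter is empty. Otherwise choose a non-zero element $f_0$ in it. For $f\in F^\times$ we have
\[
fU=U'\iff f\in f_0E^\times\iff f^{|E|-1}=f_0^{|E|-1}.
\]
The transporter is therefore a fibre of the homomorphism $H\to F^\times$ given by $h\mapsto\lambda(h)^{|E|-1}$. It is computed by a membership test in the image and Lemma~\ref{lem:tools}\ref{t:hom}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}\ref{lin:sub}]
If $\lambda(H)$ is reducible, apply Lemma~\ref{lem:subflag} to a flag $0<W<V$ and recurse. Otherwise apply Proposition~\ref{prop:irr}. In case~\ref{alt:field}, use \eqref{eq:union} with $H_0=\lambda\inv(A)$, followed by Lemma~\ref{lem:field}. In case~\ref{alt:imp}, use \eqref{eq:union} with the kernel of the action on the summands, followed by Lemma~\ref{lem:subflag}. This gives at most $m^{c+1}$ recursive calls in dimension $n/m$. By \eqref{eq:rec} there are at most $n^{c+2}$ calls in all. Each does polynomial work, including its uses of part~\ref{lin:vec}.
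\end{proof}

Restriction of scalars gives Theorem~\ref{thm:linear} over any finite field. The remaining assertion of Theorem~\ref{main:linear} follows by letting a direct product act on matrices.

\begin{cor}\label{cor:matrix}
Let $H,K\le\GL_n(\F_q)$ belong to $\Gamma_d$, and let $x\in\GL_n(\F_q)$. Then $H\cap xK$ can be computed in quantum polynomial time.
\end{cor}

\begin{proof}
The group $H\times K\in\Gamma_d$ acts linearly on the space of $n\times n$ matrices by $(h,k)\cdot Z=hZk\inv$. The transporter from the identity matrix to $x$ is $\{(h,k):h=xk\}$. Its first projection is $H\cap xK$.
\end{proof}

\section{Intersections and normalizers in black-box groups}\label{sec:bb}

We now prove Theorem~\ref{main:general}. It contains Theorem~\ref{main:solvable}, since $\nu(G)=1$ for solvable $G$.

\begin{thm}\label{thm:bb}
Let $G$ be a black-box group, let $H,K,K'\le G$ with $H\in\Gamma_d$, and let $x,a,b\in G$. One can efficiently compute
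\[
H\cap xK,\qquad\{h\in H:hah\inv=b\},\qquad\{h\in H:hKh\inv=K'\}.
\]
\end{thm}

Subsection~\ref{ssec:series} constructs a normal series of $G$ whose top factor is a permutation group and whose other factors are vector spaces. In Subsections~\ref{ssec:int} and~\ref{ssec:norm} we descend this series to compute $H\cap K$ and $N_H(K)$. Subsection~\ref{ssec:cosets} deduces the coset versions.

\subsection{A normal series}\label{ssec:series}
Permutation representations with solvable kernel are part of the approach of \cite{BB93}. We derive the form that we need from Theorem~\ref{thm:IMS}.

\begin{lem}\label{lem:radical}
One can efficiently find a homomorphism $\pi\colon G\to\Sym(\Omega)$, with $|\Omega|$ polynomial in the input size and $\nu(G)$, and normal subgroups
\begin{equation}\label{eq:series}
\ker\pi=N_0>N_1>\dots>N_t=1
\end{equation}
of $G$ such that every $N_i/N_{i+1}$ is elementary abelian.
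\end{lem}

\begin{proof}
By Lemma~\ref{lem:tools}\ref{t:series}, it suffices to make $\ker\pi$ solvable. We maintain an action $\pi$ with kernel $C$, and a solvable normal subgroup $N$ of $G$ contained in $C$. Initially $\pi$ is trivial and $N=1$. While $C\ne N$, let $S/N$ be the last non-trivial term of a composition series of $C/N$. It is subnormal in $G/N$.

If $S/N$ is abelian, replace $N$ by the normal closure of $S$ in $G$. This is a larger solvable subgroup of $C$.

Otherwise Theorem~\ref{thm:IMS} provides a faithful action of $S/N$ of polynomial degree $m$. Using Schreier generators, compute the stabilizer $M\le S$ of a point that $S$ moves. If $M=N$, replace it by $\langle N,s\rangle$ for some $s\in S\setminus N$. In either case $N<M<S$ and $|S:M|\le m$. Since $S/N$ is simple, $M$ is not normal in $S$.

The conjugates of $S/N$ generate their direct product, so there are at most $\ell$ of them. The orbit of $M$ under $N_G(S)$ has size at most $m\,|\Out(S/N)|$. By \eqref{eq:out}, the subgroup $M$ therefore has $O(\ell^2m)$ conjugates in $G$. List them and the action of the generators of $G$ on them, comparing subgroups by membership tests. Adjoin this orbit to $\Omega$ and recompute $C$. The new kernel contains $N$, which lies in every conjugate of $M$. It does not contain $S$, so it is smaller than the old kernel.

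Each round decreases $|C:N|$ by a factor of at least two. After at most $\ell$ rounds we have $C=N$.
\end{proof}

If $G$ is solvable, then $\pi$ is trivial and $N_0=G$. In the next two subsections we fix the series \eqref{eq:series}. When treating its $i$-th factor, we write
\begin{equation}\label{eq:VU}
V=N_i/N_{i+1},\qquad U=(K\cap N_i)N_{i+1}/N_{i+1}.
\end{equation}
The subspace $U$ of $V$ is invariant under conjugation by $KN_i$. It can be computed efficiently, because $K\cap N_i$ is the kernel of $K\to KN_i/N_i$.

\subsection{Intersections}\label{ssec:int}

\begin{prop}\label{prop:int}
Under the hypotheses of Theorem~\ref{thm:bb}, $H\cap K$ can be computed efficiently.
\end{prop}

\begin{proof}
We compute $H_i=H\cap KN_i$ for $i=0,\dots,t$. The group $H_0$ is the preimage in $H$ of $\pi(H)\cap\pi(K)$. It is obtained from Theorem~\ref{thm:LM} and Lemma~\ref{lem:tools}\ref{t:hom}.

Suppose that $H_i$ is known, and use the notation \eqref{eq:VU}. The group $H_i$ acts by left multiplication on the left cosets of $KN_{i+1}$ in $KN_i$. The stabilizer of the trivial coset is $H_{i+1}$. Since
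\[
N_i\cap KN_{i+1}=(K\cap N_i)N_{i+1},
\]
the map $y\mapsto yKN_{i+1}$ on $N_i$ identifies $V/U$ with this set of cosets.

For $h\in H_i$, write $h=y_hk_h$ with $y_h\in N_i$ and $k_h\in K$. Then
\[
h\,yKN_{i+1}=(hyh\inv)\,y_hKN_{i+1}\qquad(y\in N_i).
\]
Thus $h$ acts on $V/U$ by an affine map. Its linear part is conjugation by $h$, and its translation part is the class of $y_h$. For each generator $h$ of $H_i$, we find $k_h$ by lifting $hN_i$ along $K\to KN_i/N_i$. Lemma~\ref{lem:tools}\ref{t:series} then gives the affine map in coordinates. As $H_i\in\Gamma_d$, Theorem~\ref{thm:linear}\ref{lin:vec} computes the stabilizer of $0$, which is $H_{i+1}$. There are $t\le\ell$ steps, and $H_t=H\cap K$.
\end{proof}

\subsection{Normalizers}\label{ssec:norm}

\begin{prop}\label{prop:norm}
Under the hypotheses of Theorem~\ref{thm:bb}, $N_H(K)$ can be computed efficiently.
\end{prop}

\begin{proof}
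This time put $H_i=N_H(KN_i)$, so that $H_{i+1}\le H_i$ and $H_t=N_H(K)$. The group $H_0$ is the preimage in $H$ of $N_{\pi(H)}(\pi(K))$, which Theorem~\ref{thm:LM} provides.

Suppose that $H_i$ is known. The group $H_{i+1}$ preserves $U=(KN_{i+1}\cap N_i)/N_{i+1}$. By Theorem~\ref{thm:linear}\ref{lin:sub}, compute the stabilizer $H^*$ of $U$ in $H_i$. Let $\widetilde U$ be the preimage of $U$ in $N_i$, and put
\[
W=V/U,\qquad L=KN_i/\widetilde U,\qquad Q=KN_i/N_i .
\]
The group $H^*$ acts by conjugation on the extension
\[
1\longrightarrow W\longrightarrow L\longrightarrow Q\longrightarrow1 .
\]
The subgroup $KN_{i+1}/\widetilde U$ is a complement to $W$. It is the image of a unique homomorphic section $s_0\colon Q\to L$. The group $H^*$ acts on the set of all homomorphic sections by
\begin{equation}\label{eq:sections}
(h\cdot s)(q)=h\,s(h\inv qh)\,h\inv ,
\end{equation}
and $H_{i+1}$ is the stabilizer of $s_0$.

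The homomorphic sections are exactly the maps $q\mapsto\delta(q)s_0(q)$, where $\delta$ ranges over the vector space $Z^1(Q,W)$ of $1$-cocycles. In these coordinates \eqref{eq:sections} is affine. Its linear part sends $\delta$ to the cocycle $q\mapsto h\delta(h\inv qh)h\inv$, and its translation part is the cocycle belonging to $h\cdot s_0$. It remains to write this action in matrices.

Compute a presentation of $Q$ on generators $q_1,\dots,q_r$, and lift them to elements $k_j\in K$. Then $k_j$ represents $s_0(q_j)$. For $w=(w_1,\dots,w_r)\in W^r$, the value of a relator at the elements $w_js_0(q_j)$ lies in $W$ and depends linearly on $w$. Evaluation at the $q_j$ identifies $Z^1(Q,W)$ with the common kernel of these linear maps. We find the maps by evaluating the relators in $KN_i$ for each vector $w$ in a basis of $W^r$, and taking coordinates in $V$. This yields a basis of $Z^1(Q,W)$, whose dimension is at most $r\ell$.

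For each generator $h$ of $H^*$, express every $h\inv q_jh\in Q$ by a straight-line program in $q_1,\dots,q_r$. Given a section $s$, evaluate this program on representatives of $s(q_1),\dots,s(q_r)$ in $KN_i$. Conjugate the result by $h$, and multiply on the right by $k_j\inv$. We obtain an element of $N_i$ whose class in $W$ is the value at $q_j$ of the cocycle belonging to $h\cdot s$. Doing this for the zero cocycle and for each basis cocycle determines the affine map of $h$.

Theorem~\ref{thm:linear}\ref{lin:vec} now computes the stabilizer of the zero cocycle in $H^*$, which is $H_{i+1}$.
\end{proof}

\subsection{From stabilizers to transporters}\label{ssec:cosets}

\begin{proof}[Proof of Theorem~\ref{thm:bb}]
We use the standard wreath product reduction. Suppose that $G$ acts on a set containing $\xi$ and $\eta$. Let $\sigma$ generate the top group of $G\wr C_2$. The wreath product acts on pairs, with
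\[
(g_1,g_2)\sigma\cdot(\xi,\eta)=(g_1\cdot\eta,\;g_2\cdot\xi).
\]
The stabilizer of $(\xi,\eta)$ in $H\wr C_2$ contains an element outside $H\times H$ if and only if $\eta\in H\cdot\xi$. In that case every generating set of the stabilizer contains an element $(h_1,h_2)\sigma$, and $\Tr_H(\xi,\eta)=h_2H_\xi$. Note that $G\wr C_2$ is a black-box group with $\nu(G\wr C_2)=\nu(G)$, and that $H\wr C_2\in\Gamma_d$.

For the action on left cosets of $K$, we have $\Tr_H(K,xK)=H\cap xK$. The two stabilizers required are
\[
H\cap K\qquad\text{and}\qquad(H\wr C_2)\cap(1,x)(K\wr C_2)(1,x)\inv .
\]
Both are computed by Proposition~\ref{prop:int}. For the conjugation action on subgroups, with $\xi=K$ and $\eta=K'$, the two stabilizers are $N_H(K)$ and $N_{H\wr C_2}(K\times K')$. Both are computed by Proposition~\ref{prop:norm}.

Finally, let $\Delta=\{(h,h):h\in H\}\le G\times G$. The set $(b,1)\Delta(a,1)\inv$ is a left coset of $(a,1)\Delta(a,1)\inv$, and
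\[
\Delta\cap(b,1)\Delta(a,1)\inv=\{(h,h):h\in H,\ hah\inv=b\}.
\]
Conjugacy of elements is thus an instance of coset intersection in $G\times G$.
\end{proof}

\begin{rem}\label{rem:limits}
\begin{enumerate}
\item Theorem~\ref{main:solvable} has no classical polynomial-time analogue in the black-box model. The case $K=1$ of \ref{it:int} is membership testing, for which no such algorithm exists (see \cite{BS84,Wat01}).
\item Removing the hypothesis $H\in\Gamma_d$ from Theorem~\ref{thm:bb} would put graph isomorphism in $\mathsf{BQP}$. Indeed, graph isomorphism reduces to coset intersection in $\Sym(m)$ \cite{Luks93}, and $\nu(\Sym(m))\le m$.
\item Fenner and Zhang \cite{FZ04} allow two solvable subgroups of an \emph{arbitrary} black-box group, which is more general than the formulation in the conclusion of \cite{Wat01}. Our results solve that version when the ambient group is a matrix group over a finite field, or when it has polynomially bounded $\nu$. We do not settle it for black-box ambient groups having composition factors of Lie type with superpolynomial permutation degree.
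\end{enumerate}
\end{rem}

\end{document}
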